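\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={16.1cm,24cm},centering]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\col}{color}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\del}{del}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tl}{\mathbf{t}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Domino tilings and homotopy groups of spheres:\\ higher regularity of thick regions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

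\begin{abstract}
We study domino tilings in dimension $d$ through the flip complex, whose simplices are the sets of tilings that pairwise differ by disjoint flips.
We prove that the flip complex of the tilings of $\RR^d$ which are vertical outside a bounded set is homotopy equivalent to the iterated loop space $\Omega^dS^{d-1}$.
This answers a question asked by Freedman, Hastings, Nayak and Qi in 2011.
We then compute the homotopy groups of the flip complex of a cylinder over any thick base, in a range of degrees that depends only on the thickness and the dimension.
In degree zero this gives the domino group of every sufficiently thick region, and shows that thick balls are regular in all dimensions.
We also show that two tilings of a cube of side $L$ with the same twist are joined by $O(L^{d+1})$ flips inside a cube of side $O(L)$. The exponent is optimal.
\end{abstract}

\section{Introduction}

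A \emph{region} in $\RR^d$ is a finite union of unit cubes with vertices in $\ZZ^d$, and a \emph{domino} is a pair of such cubes glued along a facet.
Domino tilings of planar regions are well understood.
They are counted by a Pfaffian~\cite{Kas61}, and it is known when two of them are related by local moves.
The basic move is the \emph{flip}, which exchanges two dominoes filling a $2\times2\times1\times\dots\times1$ box for the other two.
Thurston~\cite{Thu90} showed that flips connect all tilings of a disk.
For a planar region with holes, Saldanha, Tomei, Casarin and Romualdo~\cite{STCR95} showed that the only obstruction is a homological invariant, the flux.

In higher dimensions there is a second obstruction, the \emph{twist}.
It is an integer for $d=3$ (Milet and Saldanha~\cite{MS}) and an element of $\ZZ/2$ for $d\ge4$ (Klivans and Saldanha~\cite{KS22}).
Freire, Klivans, Milet and Saldanha~\cite{FKMS22} proved that, for $d=3$, flux and twist classify tilings up to flips if the lattice may be refined.
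See~\cite{KS25} for a survey, and~\cite{HLT} for dynamics with longer moves.

Instead of refining the lattice, one may add space at the boundary.
Let $\D\subset\RR^{d-1}$ be a region.
Two tilings of cylinders $\D\times[0,2N]$ are called equivalent if flips connect them after floors of vertical dominoes are placed on top of each.
Under concatenation, the classes form the \emph{even domino group} $G_\D^+$ of Saldanha~\cite{Sal22}.
A contractible base $\D$ which is balanced (it has equally many black and white cubes) is \emph{regular} when the twist is an isomorphism on $G_\D^+$.
Balanced rectangles with sides at least three are regular~\cite{Sal22}, and de Marreiros~\cite{Mar24} extended this to nontrivial hamiltonian disks with no bottlenecks, or with small ones.
Other bottlenecks force $G_\D^+$ to have a free quotient of rank two~\cite{Mar23}.
For $d\ge4$, Klivans and Saldanha~\cite{KS22} determined which boxes are regular, and asked about regularity and domino groups of other regions.

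The groups $0,\ZZ,\ZZ/2,\ZZ/2,\dots$ that occur for $d=2,3,4,5,\dots$ are the homotopy groups $\pi_d(S^{d-1})$.
Before these results were known, Freedman, Hastings, Nayak and Qi~\cite[Section II.B]{FHNQ11} asked whether the whole \emph{space} of tilings has the homotopy type of a space of maps to $S^{d-1}$.
They pointed out that this is needed if the nonlinear sigma model is to describe the quantum dimer model.
They proved it for $d=2$, where both spaces are contractible (see also~\cite{Joj}).
For general $d$ they showed that their comparison map is onto on homotopy groups, and outlined an argument that it becomes a weak equivalence in the limit of infinitely many refinements.
They left the question itself open.

To state it, say that two tilings \emph{commute} if they differ by flips performed in pairwise disjoint boxes.
Equivalently, they commute as involutions of the set of unit cubes.
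The \emph{flip complex} $\K(\R)$ is the simplicial complex whose simplices are the sets of pairwise commuting tilings of $\R$.
Its connected components are the components under flips, and it is homotopy equivalent to the cell complex used in~\cite{FHNQ11} (Lemma~\ref{lem:KX}).
The \emph{vertical tiling} of $\RR^d$ consists of the dominoes $v\times[2c,2c+2]$, where $v$ is a unit cube of $\RR^{d-1}$ and $c\in\ZZ$.
In $\K(\RR^d)$ and $\K(\D\times[0,\infty))$ we allow only tilings which agree with it outside a bounded set.

\begin{theorem}\label{thm:space}
For every $d\ge2$, the complex $\K(\RR^d)$ is homotopy equivalent to $\Omega^dS^{d-1}$.
In particular, $\pi_j(\K(\RR^d))\cong\pi_{d+j}(S^{d-1})$ for all $j\ge0$.
\end{theorem}

For $d=3$ the first groups are $\ZZ$, $\ZZ/2$, $\ZZ/2$, $\ZZ/12$.
The first is detected by the twist.
The second says that there are exactly two classes of closed sequences of flips at a given tiling, modulo backtracking, commutation of disjoint flips, and the cycle of six flips that turns the dominoes of a $2\times2\times2$ cube through the three directions.

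Our second result keeps the base fixed, and extends regularity from connected components to higher homotopy groups.
A \emph{grid} is a family of hyperplanes $x_i=c$ with $c\in\ZZ$.
A region is \emph{$r$-thick} if it is a union of boxes of a grid whose parallel hyperplanes are at least $r$ apart.
Boxes with sides at least $r$ are $r$-thick, and so is the dilation of any region by an integer factor at least $r$.
We call a region \emph{connected} if its interior is connected, and write $\Map_*$ for the space of based maps.

\begin{theorem}\label{thm:thick}
Let $n\ge2$ and $k\ge0$.
There exists $r=r(n,k)\le C_n(k+1)^{n+1}$ such that every connected $r$-thick region $\D\subset\RR^n$ satisfies
$$\pi_j\bigl(\K(\D\times[0,\infty))\bigr)\cong\pi_{j+1}\bigl(\Map_*(\D/\partial\D,S^n)\bigr),\qquad 0\le j\le k .$$
The base points are the vertical tiling and the constant map, and for $j=0$ the group on the left is $G_\D^+$.
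If $\D$ is homeomorphic to a ball then the group on the right is $\pi_{n+j+1}(S^n)$.
\end{theorem}

\begin{corollary}\label{cor:group}
Let $\D\subset\RR^n$ be connected and $r(n,0)$-thick, with interior $U$.
Then $G_\D^+\cong H_1(U;\ZZ)\oplus\ZZ$ if $n=2$, and $G_\D^+\cong H_1(U;\ZZ)\oplus\ZZ/2$ if $n\ge3$.
If moreover $\D$ is a balanced ball then it is regular.
\end{corollary}

The required thickness does not depend on the size, shape or topology of $\D$.
Some thickness is necessary, by~\cite{Mar23}.
Our constants are large, so that for $n=2$ and $k=0$ the theorems of~\cite{Mar24} apply to many disks that we do not reach.

The proofs turn tilings into maps with bounded Lipschitz constant, and conversely.
Combined with a theorem of Berdnikov and Manin~\cite{BM22}, this also controls the number of flips.

\begin{theorem}\label{thm:count}
For each $d\ge3$ there are integers $q$ and $C$ with the following property.
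Let $L\ge4$ be even, and consider two tilings of $[0,L]^d$ with the same twist.
Their extensions to $[0,qL]^d$ by vertical dominoes are joined by at most $CL^{d+1}$ flips.
Some such pairs require $L^{d-1}(L^2-1)/6$ flips, however much space is added.
\end{theorem}

Several ingredients come from earlier work.
The labeling of dominoes by signed coordinate vectors, the cells of the space of tilings, and the idea of reading a tiling from a slowly varying map are from~\cite{FHNQ11}.
Refinement is as in~\cite{FKMS22}.
Lemma~\ref{lem:insert} and Proposition~\ref{prop:loop} are versions for families of two results of~\cite{Sal22}: pairs of vertical floors can be moved by flips, and $G^+_\D$ is the fundamental group of a finite complex.
Our finite complex is a space of particles on $\D$, akin to those of Abrams~\cite{Abr00}, and its comparison with a mapping space is in the spirit of McDuff~\cite{McD75}.
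In place of the hamiltonian paths and cycles of~\cite{Sal22,Mar24} we use many disjoint lanes, each of which visits every part of $\D$.
The proofs of Theorems~\ref{thm:space} and~\ref{thm:thick} use neither the refinement statement of~\cite{FHNQ11} nor any earlier regularity theorem.

Section~\ref{sec:def} introduces a model for the flip complex and studies the insertion of floors.
Section~\ref{sec:fields} compares this model with vector fields, for arbitrary regions.
Theorems~\ref{thm:space}, \ref{thm:thick} and~\ref{thm:count} are proved in Sections~\ref{sec:loops}, \ref{sec:thick} and~\ref{sec:count}, respectively.

\section{Definitions}\label{sec:def}

In this section, we replace the flip complex by a polyhedron that also makes sense for regions of dimension less than $d$.
We fix $d\ge2$, write $\|\cdot\|$ for the $\ell^1$ norm, and let $S\cong S^{d-1}$ be the unit sphere of this norm in $\RR^d$.
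Between spaces, $\simeq$ denotes weak homotopy equivalence.
We need two standard facts.

\begin{fact}[Smale~\cite{Sma57}]\label{fact:smale}
A piecewise linear surjection between compact polyhedra whose fibers are all contractible is a homotopy equivalence.
\end{fact}

\begin{fact}[see the proof of Proposition A.11 in~\cite{Hat02}]\label{fact:tel}
The homotopy type of the mapping telescope of a sequence $A_0\to A_1\to\cdots$ does not change if the maps are replaced by homotopic ones, or if consecutive maps are composed in pairs.
\end{fact}

Let $\R\subset\RR^n$ be a region, with $n\le d$.
A \emph{wall} is a hyperplane $x_i=c$ with $c\in\ZZ$.
Its \emph{type} is the vector $e_i\in\RR^d$ if $c$ is odd, and $-e_i$ if $c$ is even.
The \emph{types of $\R$} are thus $\pm e_1,\dots,\pm e_n$.
A unit cube $v$ has exactly one facet of each type $a$, and we denote the cube across that facet by $\tau_av$.
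The involutions $\tau_a$ and $\tau_b$ commute unless $b=-a$.
We identify regions that differ by a translation in $2\ZZ^n$.

A \emph{state} of $\R$ is a map $u$ from the unit cubes of $\R$ to $S$ such that, for every cube $v$ and every type $a$ of $\R$,
\begin{equation}\label{eq:rule}
\ip{u(v)}{a}>0\quad\Longrightarrow\quad \tau_av\subset\R\ \text{ and }\ u(\tau_av)=u(v).
\end{equation}
The states form a compact polyhedron $X(\R)$.
Allowing values in $\RR^d\smallsetminus\{0\}$ gives a space $Y(\R)$, which retracts by deformation onto $X(\R)$.
We often use that~\eqref{eq:rule} survives when all values are composed with one map that creates no new positive component along a type of $\R$.

The \emph{block} of $v$ in a state $u$ is the orbit of $v$ under the $\tau_a$ with $\ip{u(v)}a>0$.
It is a box with sides $1$ and $2$ on which $u$ is constant, and the blocks partition $\R$.

When $n=d$, a tiling $\tl$ defines the state $u_\tl$ that assigns to both cubes of each domino the type of the facet between them.
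For the vertical tiling this is the constant $e_d$.
The states with a given partition into blocks form a product of open simplices, with one factor of dimension $s-1$ for each block of $2^s$ cubes.
These are the cells described in~\cite{FHNQ11}.

\begin{lemma}\label{lem:KX}
For a region $\R\subset\RR^d$, the map $\tl\mapsto u_\tl$ extends linearly to a homotopy equivalence $\K(\R)\to X(\R)$.
\end{lemma}

\begin{proof}
Suppose that $\tl$ and $\tl'$ commute, and let $a=u_\tl(v)$.
Then $u_{\tl'}(v)\ne-a$ and $u_{\tl'}(\tau_av)=u_{\tl'}(v)$.
Hence a convex combination of pairwise commuting tilings has values in $S$ and satisfies~\eqref{eq:rule}.

Now fix a state $u$.
Call $\tl$ subordinate to $u$ if on each block $u_\tl$ is a constant $a$ with $\ip ua>0$.
The subordinate tilings commute pairwise, so they span a simplex.
Choosing $a$ independently in each block, with probability $\ip ua$, shows that $u$ lies in the image of this simplex.
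By the first paragraph, any tiling that has positive weight in a preimage of $u$ is subordinate to $u$.
The fiber over $u$ is therefore a nonempty convex subset of one simplex, and Fact~\ref{fact:smale} applies.
\end{proof}

We return to the case $n\le d$.
Suppose that the part of $\R$ between two walls perpendicular to $e_i$ is a product $G\times[0,N]$, with $N\ge1$.
We call it a \emph{slab}, and its $N$ slices of thickness one are its \emph{floors}, whatever the direction $i$.
Let $\R^+$ be obtained by lengthening the slab to $N+2$ floors and translating everything above it by $2e_i$.
For $1\le h\le N$, the \emph{insertion} $\sigma_h\colon X(\R)\to X(\R^+)$ replaces floor $h$ of a state by three copies of it.
For $1\le h\le N+1$, let $Z_h\subset X(\R^+)$ be the set of states whose floors $h$ and $h+1$ are equal, and let $Z=Z_1\cup\dots\cup Z_{N+1}$.

\begin{lemma}\label{lem:insert}
Deleting floors $h$ and $h+1$ defines a homotopy equivalence $\del_h\colon Z_h\to X(\R)$. Moreover:
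\begin{enumerate}
\item The maps $\sigma_1,\dots,\sigma_N$, and all continuous sections of all the maps $\del_h$, are homotopic to each other as maps to $X(\R^+)$.
\item The map $\sigma_N\colon X(\R)\to Z$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The two walls bounding the pair of floors $h,h+1$ have the same type $a$.
Consider a state in $Z_h$ and a column parallel to $e_i$.
If one of the cubes of this column adjacent to these walls has a positive $a$-component, then all four such cubes belong to $\R^+$ and have the same value.
Thus the deletion produces a state.

Fix $u\in X(\R)$, and consider the wall at which the pair is to be put back.
Let $G'\subset G$ be the set of columns in which a block of $u$ crosses this wall.
A point of the fiber over $u$ is a floor $p$ that agrees on $G'$ with the crossing blocks, has $\ip pa\le0$ on $G\smallsetminus G'$, and satisfies~\eqref{eq:rule} within $G\smallsetminus G'$ for the types perpendicular to $e_i$.
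One such floor is given by $p=-a$ on $G\smallsetminus G'$.
The homotopy $(1-t)p-ta$ on $G\smallsetminus G'$ contracts the fiber to it.
By Fact~\ref{fact:smale}, $\del_h$ is a homotopy equivalence, and so is its restriction over any subpolyhedron of $X(\R)$.

Two sections of a homotopy equivalence are homotopic, and $\sigma_h$ is a section of both $\del_h$ and $\del_{h+1}$.
This proves the first item.

For the second, write $Z_{>h}=Z_{h+1}\cup\dots\cup Z_{N+1}$, where $h\le N$.
Let $T\subset X(\R)$ be the set of states whose floors $l$ and $l+1$ are equal for some $l$ with $h\le l<N$. Then
$$Z_h\cap Z_{>h}=\sigma_h(X(\R))\cup\del_h^{-1}(T).$$
The image $\sigma_h(T)$ is a deformation retract of $\del_h^{-1}(T)$, so $\sigma_h(X(\R))$ is a deformation retract of $Z_h\cap Z_{>h}$.
It is also a deformation retract of $Z_h$.
Hence $Z_h$ deformation retracts onto $Z_h\cap Z_{>h}$, and $Z_h\cup Z_{>h}$ deformation retracts onto $Z_{>h}$.
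By induction, $Z_{N+1}\subset Z$ is a homotopy equivalence.
Finally, $\sigma_N$ is a section of $\del_{N+1}$.
\end{proof}

For odd $q$, the \emph{refinement} $\rho\colon X(\R)\to X(q\R)$ gives the value $u(V)$ to all unit cubes in the dilated cube $qV$.
It repeats every floor $q$ times, one direction after another, and is therefore a composition of insertions.
In the same way, refining only the second factor of a product gives $\rho\colon X(\D\times\R)\to X(\D\times q\R)$.

\section{Vector fields}\label{sec:fields}

In this section, we determine the limit of the spaces $X(\D\times\R)$ under refinement of $\R$.
Here $\D$ is a region in the first few coordinates of $\RR^d$, and $\R$ is a region in the next ones, whose set of indices we call $J$.
The total dimension is at most $d$.
The factor $\D$ may be a point, in which case we omit it from the notation.

A \emph{field} is a continuous map $f\colon\R\to Y(\D)$ whose components $f_g\colon\R\to\RR^d\smallsetminus\{0\}$, indexed by the unit cubes $g$ of $\D$, satisfy
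\begin{equation}\label{eq:bc}
\ip{f_g(x)}a\le0\quad\text{whenever $x$ lies in a facet of type $a$ contained in $\partial\R$.}
\end{equation}
Let $\Gamma(\D;\R)$ be the space of fields, with the uniform topology.

The \emph{folding map} $F\colon\RR^J\to[-1,1]^J\subset\RR^d$ acts on each coordinate by the function that equals $1$ at odd integers, $-1$ at even integers, and is affine in between.
It maps each unit cube onto $[-1,1]^J$, doubling distances.
A point $x$ lies on a wall of type $a$ if and only if $\ip{F(x)}a=1$.

\begin{lemma}\label{lem:boundary}
Let $\beta\colon\partial\R\to\RR^d\smallsetminus\{0\}$ be continuous and satisfy~\eqref{eq:bc}.
The inclusion into $\Gamma(\R)$ of the space of fields extending $\beta$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Restriction to $\partial\R$ is a fibration from $\Gamma(\R)$ to the space of all such $\beta$.
On a facet of type $a$ we have $\ip{-F}a=-1$.
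Hence the straight-line homotopy to $-F$ never vanishes, and it contracts the base.
\end{proof}

We first pass from states to fields.
Set $\eta=1/(8d)$.
Let $\kappa\colon\RR\to[0,1]$ equal $1$ on $(-\infty,0]$, equal $0$ on $[\eta,\infty)$, and be affine in between.
For a type $a$ and $t\in[0,1]$, put
$$h_{a,t}(y)=(1-c)y-ca,\qquad\text{where } c=t\,\kappa(\ip ya).$$
For $y\in S$ and $z\in[-1,1]^J$, define $H(y,z)$ by applying to $y$ the maps $h_{\sign(z_i)e_i,\,|z_i|}$, for $i\in J$ in increasing order.
A step with $z_i=0$ is the identity.

\begin{lemma}\label{lem:H}
The map $H$ is Lipschitz, $H(y,0)=y$, and $\|H(y,z)\|\ge3/4$.
Moreover, let $a=\pm e_i$ with $1\le i\le d$, and suppose that $\ip za\ge0$.
\begin{enumerate}
\item If $\ip ya\le0$ then $\ip{H(y,z)}a\le0$.
\item If $i\in J$ and $\ip{H(y,z)}a>\eta$, then $H(y,z)$ does not change when $z_i$ varies subject to $\ip za\ge0$.
\item If $\ip za=1$ and $\ip ya\le0$, then $H(y,z)$ equals a vector determined by $z$ alone.
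\end{enumerate}
\end{lemma}

\begin{proof}
Each step is Lipschitz in $y$ and $z_i$, and preserves the unit ball.
A step with $c>0$ has $\ip ya<\eta$, so
$$\|h_{a,t}(y)\|\ge(1-c)(\|y\|-2\eta)+c\ge\|y\|-2\eta .$$
Thus $\|H\|\ge1-2d\eta=3/4$.

Every step other than the $i$-th multiplies the $a$-component by a number in $[0,1]$.
The $i$-th step, if there is one, replaces this component $s$ by $(1-c)s-c\le\max\{s,0\}$.
This gives the first item.
In the second item, it shows that $s>\eta$ just before step $i$.
That step is then the identity for all the allowed values of $z_i$.

In the third item, step $i$ produces $-a$, whose later coordinates vanish.
Let $l\ge i$ be the largest index with $|z_l|=1$.
If $l>i$ then the $l$-th coordinate is still zero just before step $l$.
In either case step $l$ produces $-z_le_l$, and the remaining steps depend only on $z$.
\end{proof}

The \emph{interpolation} of $u\in X(\D\times\R)$ is
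$$(Iu)_g(x)=H\bigl(u(g\times v),F(x)\bigr)\qquad\text{for $x$ in a unit cube $v\subset\R$.}$$
Suppose that $x\in v\cap v'$ and $u(g\times v)\ne u(g\times v')$.
By~\eqref{eq:rule}, each of these two values has a nonpositive component along the type of some wall through $x$.
The third item of Lemma~\ref{lem:H} then shows that the two formulas agree at $x$.
The first item gives~\eqref{eq:bc}, and also~\eqref{eq:rule} for the types of $\D$.
So $I\colon X(\D\times\R)\to\Gamma(\D;\R)$ is well defined and continuous.
On each unit cube, $(Iu)_g$ has a Lipschitz constant bounded in terms of $d$.

We now go in the opposite direction.
Let $\lambda\colon\RR^d\to[-1,1]^J$ send $y$ to the vector of the numbers $y_i/(2\eta)$, $i\in J$, truncated to $[-1,1]$.
For $\|y\|\ge1/2$, set
$$\theta(y)_i=\sign(y_i)\max\{|y_i|-2\eta,0\}\quad(1\le i\le d),\qquad \Theta(y)=\theta(y)/\|\theta(y)\|\in S .$$
As $\|\theta(y)\|\ge1/4$, the map $\Theta$ is Lipschitz.
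The vectors $y$ and $\Theta(y)$ lie in a common closed orthant, and the straight-line homotopy from $y$ to $\Theta(y)$ creates no new positive component.

A \emph{node} of $f_g$ is a point $p\in\R$ such that
$$F(p)=\lambda(f_g(p)).$$
By Brouwer's theorem, every closed unit cube $v\subset\R$ contains a node.
We call $f$ \emph{simple} if, for all $g$, we have $\|f_g\|\ge1/2$ and each $v$ contains exactly one node $p(g,v)$.
The \emph{discretization} of a simple field is
$$(\Delta f)(g\times v)=\Theta\bigl(f_g(p(g,v))\bigr).$$

This is a state.
Indeed, suppose that this value has a positive $a$-component, so that $\ip{f_g(p)}a>2\eta$ at $p=p(g,v)$.
If $a$ is a type of $\R$ then $\ip{F(p)}a=1$, so $p$ lies on the facet of $v$ of type $a$.
By~\eqref{eq:bc} the cube $\tau_av$ belongs to $\R$, and $p$ is its node as well.
If $a$ is a type of $\D$ then $f_{\tau_ag}(p)=f_g(p)$, so $p=p(\tau_ag,v)$.
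In both cases~\eqref{eq:rule} holds.
A limit of nodes is a node, so uniqueness also implies that $\Delta$ is continuous on the set of simple fields.

Fix $\delta\in(0,\eta/d)$ so small that $\|H(\Theta y,z)-H(\Theta y',z)\|\le1/4$ whenever $\|y\|,\|y'\|\ge1/2$ and $\|y-y'\|\le d\delta$.
A field is \emph{slow} if each $f_g$ has norm at least $1/2$ and is $\delta$-Lipschitz on every unit cube.
Let $\F(\R)$ be the space of slow fields.
A slow field is simple, since two nodes in one cube satisfy
\begin{equation}\label{eq:contract}
2\|p-p'\|=\|\lambda(f_g(p))-\lambda(f_g(p'))\|\le\frac{\delta}{2\eta}\|p-p'\| .
\end{equation}

Write $f^{(q)}(x)=f(x/q)$.
In the rest of this section, $q$ is any odd integer larger than a suitable constant depending only on $d$.
In particular, $(Iu)^{(q)}$ is slow for every $u$.

\begin{lemma}\label{lem:DI}
The map $u\mapsto\Delta\bigl((Iu)^{(q)}\bigr)$ is homotopic to $\rho\colon X(\D\times\R)\to X(\D\times q\R)$.
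\end{lemma}

\begin{proof}
Define a continuous function $\varphi_0\colon\RR\to\RR$ as follows.
For $c\in\ZZ$, it equals $c$ at $qc$ and equals $c+\frac12$ on $[qc+\frac18,q(c+1)-\frac18]$, and it is affine on the remaining intervals.
Let $\Phi_s$ act on each coordinate by $x\mapsto(1-s)\varphi_0(x)+sx/q$.
For every unit cube $V\subset\R$, it maps $qV$ onto $V$, respecting facets.
So $f^s=(Iu)\circ\Phi_s$ is a field on $q\R$, and $f^1=(Iu)^{(q)}$.
We claim that $f^s$ is simple for all $s\in[0,1]$, although it need not be slow.

The \emph{core} of $qV$ is the set of its points at distance at least $\frac18$ from each facet.
Let $\pi$ be the nearest-point projection of $qV$ onto the core, and let $p\in qV$ be a node of $f^s_g$.
Suppose that $p$ is within $\frac18$ of the facet of $qV$ of type $a=\pm e_i$.
Then $\ip{F(p)}a\ge3/4$, and the node equation gives $\ip{f^s_g(p)}a\ge3\eta/2$.
While the $i$-th coordinate moves from $p_i$ to $\pi(p)_i$, the vector $z=F(\Phi_s(\cdot))$ satisfies $\ip za\ge0$.
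By the second item of Lemma~\ref{lem:H}, the value of $f^s_g$ does not change.
We may thus repeat the argument for the other coordinates, and obtain
$$f^s_g(p)=f^s_g(\pi(p))\qquad\text{for every node }p\in qV .$$
On the core, $\Phi_s$ is $(1/q)$-Lipschitz, so $f^s_g$ is $\delta$-Lipschitz.
Since $\pi$ does not increase distances,~\eqref{eq:contract} holds for any two nodes in one unit cube of $qV$.
The claim follows.

We therefore have a homotopy $\Delta f^s$.
On the core of $qV$, the function $f^0_g$ is the constant $u(g\times V)$.
Hence $\Delta f^0=\Theta\circ\rho u$, and a straight line joins this state to $\rho u$.
\end{proof}

The next two proofs use the following consequence of~\eqref{eq:rule}.
\begin{equation}\label{eq:local}
\begin{minipage}{0.86\textwidth}
Suppose that $f_g$ varies by less than $2\eta$ on a box $B\subset\R$, and let $a$ be a type of $\D$.
If $\ip{\Theta f_g}a>0$ somewhere on $B$, then $f_{\tau_ag}=f_g$ on all of $B$.
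\end{minipage}
\end{equation}

\begin{lemma}\label{lem:ID}
The maps $f\mapsto(I\Delta f)^{(q)}$ and $f\mapsto f^{(q)}$ from $\F(\R)$ to $\F(q\R)$ are homotopic.
\end{lemma}

\begin{proof}
We join $I\Delta f$ to $f$ in three stages.
The first is the straight line from $I\Delta f$ to the field $H(\Theta f_g(x),F(x))$.
By the choice of $\delta$ these two differ by at most $1/4$, so the norm stays at least $1/2$.
On a unit cube $v$, the $g$-th component of this homotopy is determined by the restriction of $f_g$ to $v$.
For a type $a$ of $\D$, it can have a positive $a$-component only if $\Theta f_g$ has one somewhere on $v$.
So~\eqref{eq:local} shows that the homotopy takes values in $Y(\D)$.

The second stage is $H(\Theta f_g(x),sF(x))$, with $s$ decreasing from $1$ to $0$.
The third is the straight line from $\Theta f$ to $f$.
These two stages take values in $Y(\D)$, and all three preserve~\eqref{eq:bc}, by the first item of Lemma~\ref{lem:H}.
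All the fields involved have norm at least $1/2$, and their Lipschitz constants on unit cubes are bounded in terms of $d$.
They become slow after dilation by $q$.
\end{proof}

\begin{prop}\label{prop:limit}
The telescope of the refinements
$$X(\D\times\R)\to X(\D\times q\R)\to X(\D\times q^2\R)\to\cdots$$
is weakly homotopy equivalent to $\Gamma(\D;\R)$.
Up to rescaling, the bijection between path components is induced by $I$ in one direction, and by $\Delta$ on slow fields in the other.
\end{prop}

\begin{proof}
Consider the alternating sequence
$$\F(\R)\xrightarrow{\ \Delta\ }X(\D\times\R)\xrightarrow{\,u\mapsto(Iu)^{(q)}\,}\F(q\R)\xrightarrow{\ \Delta\ }X(\D\times q\R)\longrightarrow\cdots .$$
By Lemmas~\ref{lem:DI} and~\ref{lem:ID} and Fact~\ref{fact:tel}, our telescope is homotopy equivalent to that of the spaces $\F(q^j\R)$ under dilation.
Rescaling identifies $\F(q^j\R)$ with the set $\F_j\subset\Gamma(\D;\R)$ of fields of norm at least $1/2$ that are $\delta q^j$-Lipschitz on unit cubes.
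It remains to deform any compact family of fields into some $\F_{j'}$, in such a way that its members lying in a given $\F_j$ stay in $\F_{j'}$.

First normalize all values to have norm one, and call the resulting fields $f$.
Next move along a straight line from $f$ to $\Theta f$.
Finally, subdivide $\R$ into small equal cubes, and move along a straight line to the multilinear interpolation of the values of $\Theta f$ at their vertices.
By equicontinuity, a fine enough subdivision keeps the norms at least $1/2$ and makes~\eqref{eq:local} applicable to each small cube.
The values then stay in $Y(\D)$.
Condition~\eqref{eq:bc} is preserved, because the interpolation on a facet uses only vertices of that facet.
The final fields are uniformly Lipschitz, and so are all the fields visited by members of $\F_j$.
\end{proof}

\section{Loop spaces}\label{sec:loops}

In this section, we prove Theorem~\ref{thm:space} and its analogue for cylinders.
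In both cases Lemma~\ref{lem:insert} allows us to trade refinement for extra space.

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Let $Q=[-2,2]^d$.
The complex $\K(\RR^d)$ is the increasing union of the subcomplexes $\K(q^jQ)$.
By Lemma~\ref{lem:KX}, it is equivalent to the telescope of the maps $X(q^jQ)\to X(q^{j+1}Q)$ that extend a state by the constant $e_d$.

Such a map is a composition of steps, each of which adds two floors with the value $e_d$ at one end of a box with even vertices.
A box is a slab in every direction, and a step is a section of $\del_1$ or of $\del_{N+1}$.
By Lemma~\ref{lem:insert}, a step is homotopic to every insertion in the same direction.
Hence the extension map is homotopic to $\rho$.

Fact~\ref{fact:tel} and Proposition~\ref{prop:limit} now give $\K(\RR^d)\simeq\Gamma(Q)$.
The facets in $\partial Q$ have types $-e_1,\dots,-e_d$, so the constant $\beta=e_d$ satisfies~\eqref{eq:bc}.
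By Lemma~\ref{lem:boundary}, $\Gamma(Q)\simeq\Omega^dS^{d-1}$.
Both $\K(\RR^d)$ and $\Omega^dS^{d-1}$ have the homotopy type of CW complexes, which completes the proof.
\end{proof}

It follows that the particular comparison map of~\cite{FHNQ11} is a weak equivalence.
Indeed, they show that it is onto on homotopy groups (in degree zero the operation is juxtaposition), and a surjective homomorphism between isomorphic finitely generated abelian groups is injective.

If $\D\subset\RR^{d-1}$ then the constant $e_d$ is a state of $\D$.
We take it as the base point of $X(\D)$.

\begin{prop}\label{prop:loop}
For every region $\D\subset\RR^{d-1}$, we have $\K(\D\times[0,\infty))\simeq\Omega X(\D)$.
The induced bijection $G_\D^+\to\pi_1(X(\D))$ is an isomorphism of groups.
\end{prop}

\begin{proof}
Apply the previous argument in the vertical direction only.
This gives $\K(\D\times[0,\infty))\simeq\Gamma(\D;[0,2])$.
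The latter is the space of paths in $Y(\D)$ with both endpoints in $\{u:\ip{u(g)}{e_d}\ge0\text{ for all }g\}$.
This subspace contracts to the base point along straight lines, so $\Gamma(\D;[0,2])\simeq\Omega Y(\D)\simeq\Omega X(\D)$.

For a tiling $\tl$ of $\D\times[0,2N]$, the path $Iu_\tl$ begins and ends at the base point, because $h_{-e_d,1}(y)=e_d$ when $y_d\ge0$.
Vertical tilings give constant loops, and concatenation of tilings gives concatenation of loops.
\end{proof}

\section{Regularity of thick regions}\label{sec:thick}

In this section, we prove Theorem~\ref{thm:thick}.
Let $\D\subset\RR^n$ be connected, where $n=d-1\ge2$.
In view of Propositions~\ref{prop:limit} and~\ref{prop:loop}, we must show that refinement does not change the low homotopy groups of $X(\D)$ when $\D$ is thick.
The plan is to deform a family of states until each member has two equal consecutive floors, and then to apply Lemma~\ref{lem:insert}.

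We think of states as configurations of particles.
Let $\col(v)=\pm1$ be the checkerboard coloring.
A cube $v$ is \emph{static} in a state $u$ if it is a block by itself, that is, if $u(v)=\pm e_d$.
It is then a \emph{particle} if $u(v)=\col(v)e_d$, and a \emph{hole} otherwise.
The sum
\begin{equation}\label{eq:mass}
\sum_{v\subset\D}\tfrac12\bigl(1+\col(v)\ip{u(v)}{e_d}\bigr)
\end{equation}
is the number of particles plus half the volume of the nonstatic blocks.
It is continuous and integer valued, hence constant on each component of $X(\D)$.

A particle and an adjacent hole have the same value.
If $a$ is the type of their common facet, then turning this value through $a$ to its opposite exchanges the particle and the hole.
We call this path of states a \emph{hop}.

More generally, a particle $v$ and a hole $v'$ in a connected static subregion can be exchanged by a \emph{transfer}.
Choose a simple path from $v$ to $v'$ in the subregion.
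Move the last particle of this path to $v'$ by hops, then move the preceding particle to the place just vacated, and so on.
At the end only $v$ and $v'$ have changed.
At each moment at most five cubes differ from their initial values: $v'$, the origin and destination of the particle in motion, and the two cubes of its current hop.

Fix $k\ge1$ and put $\nu=2^nk$.
A \emph{family} is a continuous map $\alpha\colon P\to X(\D)$, where $P$ is a finite complex of dimension at most $k$.
The next lemma says that, in a family, operations on disjoint subregions can be carried out with at most $\nu$ exceptions.

\begin{lemma}\label{lem:move}
Let $\Lambda_1,\dots,\Lambda_s\subset\D$ be subregions, no two of which share a unit cube.
For each $i$ and each entirely static state $w$ of $\Lambda_i$, choose a path $\gamma_{i,w}\colon[0,1]\to X(\Lambda_i)$ starting at $w$.
Every family $\alpha$ admits a homotopy in two stages such that, for each $x\in P$:
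\begin{enumerate}
\item During the first stage, the static cubes of $\alpha(x)$ keep their values.
\item During the second, each $\Lambda_i$ which starts in an entirely static state $w$ follows an initial part of $\gamma_{i,w}$, and nothing else changes.
\item All but at most $\nu$ of the $\Lambda_i$ start the second stage entirely static and follow their whole path.
\end{enumerate}
\end{lemma}

\begin{proof}
The states with a given partition into blocks, and with given values on the static cubes, form an open cell of $X(\D)$.
Its closure is a product of balls, with one factor of dimension $l$ for each block of $2^l>1$ cubes.
(That factor is the suspension of an $(l-1)$-simplex.)
States on the boundary of the cell have strictly finer partitions, and have the same values on its static cubes.

A cell with more than $\nu$ nonstatic cubes has more than $k$ nonstatic blocks, and so has dimension greater than $k$.
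We push $\alpha$ off these cells onto their boundaries, treating them in increasing order of the number of blocks.
When its turn comes, each such cell is open in the union of the remaining cells, so the usual general position argument applies.
Static cubes keep their values, and each state $u$ of the new family has at most $\nu$ nonstatic cubes.
We finish the first stage with the straight line from $u$ to $\Theta\circ u$.

Let $\varepsilon_i(u)$ be the largest of the numbers $|\ip{u(v)}{e_l}|$ with $v\subset\Lambda_i$ and $l\le n$.
On the open set where $\varepsilon_i<2\eta$, the restriction $w$ of $\Theta\circ u$ to $\Lambda_i$ is entirely static and locally constant in $u$.
There we run $\gamma_{i,w}$ up to time $\max\{0,1-\varepsilon_i/\eta\}$.
This produces states of $\D$, since no block crosses the boundary of $\Lambda_i$.
It does nothing where $\varepsilon_i\ge\eta$, so it extends continuously to the whole family.
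Finally, $\varepsilon_i(u)=0$ for all but at most $\nu$ indices $i$.
\end{proof}

We now fix the constants
$$M=12n\nu,\qquad b=2(12M)^n,\qquad m_0=(3b)^{n-1},\qquad m=m_0+5M+1,\qquad r=(\nu+1)b .$$
They satisfy $b^n/(6M)\ge(b/(4M))^n=6m_0\ge2m$.
In the next three lemmas, $\D$ is a union of boxes of a grid whose spacings lie in $[b,3b]$.
We call these boxes \emph{rooms}.

\begin{lemma}\label{lem:lanes}
The region $\D$ can be partitioned into $M$ connected subregions, called \emph{lanes}, with the following property.
In every room, each lane contains a box of at least $2m$ unit cubes and occupies at most a fraction $2n/M$ of the volume.
\end{lemma}

\begin{proof}
Cut each interval of the grid, of length $\ell$ say, into $2M$ integer intervals with lengths between $\ell/(4M)$ and $\ell/M$.
Every room is then divided into $(2M)^n$ small boxes, each of volume at least $2m$.
Index them in the natural way by $x\in\{\pm\frac12,\dots,\pm(M-\frac12)\}^n$.

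The lanes will be concentric shells around a spanning tree of the adjacency graph of the rooms.
Define the \emph{level} of a small box $x$ as the minimum of the following numbers: $\|x\|_\infty$, and $\max_{l\ne i}|x_l|$ for each direction $e=\pm e_i$ in which an edge of the tree leaves the room and $\ip xe>0$.
For $j\in\{\frac12,\dots,M-\frac12\}$, lane $j$ is the union of the small boxes of level $j$.
It contains the box $(j,\dots,j)$ of each room.
Each of its boxes has a coordinate equal to $\pm j$, which gives the bound $2n/M$.

We prove that lane $j$ is connected by building the tree one leaf at a time.
For a single room, it is the shell $\|x\|_\infty=j$, which is connected because $n\ge2$.
Suppose that a room $B'$ is attached to a room $B$, say in the direction $e_1$, and write $x=(x_1,x')$.
Before the attachment, a box of $B$ with $x_1>0$ has level between $x_1$ and $\|x\|_\infty$.
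It follows that in $B$ the lane loses exactly the cap $\{x_1=j,\ \|x'\|_\infty<j\}$, keeps the rim $\{x_1=j,\ \|x'\|_\infty=j\}$, and gains exactly the tube $\{x_1>j,\ \|x'\|_\infty=j\}$.
In $B'$ it gains the tube $\{x_1<j,\ \|x'\|_\infty=j\}$ and the end $\{x_1=j,\ \|x'\|_\infty\le j\}$.
The union of the rim, the two tubes and the end is connected, since each of its boxes is joined to the end along the direction $e_1$.
The lost cap was adjacent to the rest of the old lane only through the rim.
So the new lane is connected.
\end{proof}

Let $A(c)\subset X(\D)$ be the set of states with at least $c$ particles and at least $c$ holes in every room.
A homotopy $\alpha_t$ of a family is \emph{based} if it is stationary at every $x$ that $\alpha_0$ sends to the base point.

\begin{lemma}\label{lem:spread}
Every family $\alpha_0$ in the component of the base point admits a based homotopy $\alpha_t$ with $\alpha_1(P)\subset A(m)$.
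Moreover, if $\alpha_0(x)\in A(c)$ with $c\le m$, then $\alpha_t(x)\in A(c-5M)$ for all $t$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:move} to the lanes.
Given an entirely static state of a lane, we count its particles and holes room by room, and define its path as follows.
If it has more than $m$ particles in one room and fewer than $m$ in another, transfer a particle from the first room to the second, within the lane.
Do the same for holes, and continue as long as possible.

The lane has at least $2m$ cubes in each room.
Hence a completed transfer decreases none of the counts, once they are truncated at $m$, and increases one of them.
So the process stops.
Let $R$ be the number of rooms.
If the lane has at least $mR$ particles, it ends with at least $m$ particles in every room, and likewise for holes.
For the base state the path is constant, since a box of at least $2m$ cubes has at least $m$ cubes of each color.

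Suppose that $\alpha_0(x)\in A(c)$.
The first stage preserves this.
At the start of the second stage, let $c_i$ be the number of particles of lane $i$ in a given room.
At all later times this room contains at least $\sum_i(\min\{c_i,m\}-5)\ge c-5M$ particles.
The same holds for holes.

It remains to examine the final state.
The sum~\eqref{eq:mass} equals its value at the base point, which is the number of cubes of color $+1$.
This is at least $|\D|/3$, where $|\D|$ is the volume.
The lanes excepted in the third item of Lemma~\ref{lem:move} have total volume at most $2n\nu|\D|/M=|\D|/6$.
The other lanes therefore contain at least $|\D|/6$ particles, and one of them contains at least $Rb^n/(6M)\ge mR$.
This lane ends with at least $m$ particles in every room.
In the same way, some lane ends with at least $m$ holes in every room.
\end{proof}

Now fix a slab of $\D$ made of at least $\nu+1$ layers of rooms.
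Let $W\subset X(\D)$ be the set of states that equal $e_d$ on the two lowest floors of at least one of these layers.

\begin{lemma}\label{lem:clear}
Let $c\ge m_0$.
Every family $\alpha_0\colon P\to A(c)$ admits a based homotopy $\alpha_t$ with $\alpha_1(P)\subset W\cap A(c-1)$.
Moreover, if $\alpha_0(x)\in W$ then $\alpha_t(x)\in W$ for all $t$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:move} to the rooms of the slab.
On the two lowest floors of a room, the base state has at most $m_0$ particles and at most $m_0$ holes.
So an entirely static state of the room with at least $m_0$ of each can be changed, by a sequence of hops inside the room, into one that equals $e_d$ on these floors.
Choose such a sequence as its path.
Choose the constant path if the two floors already equal $e_d$, or if there are too few particles or holes.

The resulting homotopy is based and preserves $W$.
In each room at most one hop is in progress at a time, so the homotopy stays in $A(c-1)$.
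For each $x$ at most $\nu$ rooms are exceptional, so in some layer all rooms follow their whole path.
Hence $\alpha_1(x)\in W$.
\end{proof}

\begin{prop}\label{prop:stable}
Let $\D$ be connected and $r$-thick.
Let $\D^+$ be obtained by lengthening the slab between two consecutive hyperplanes of its grid.
Then every insertion $X(\D)\to X(\D^+)$ in this slab induces an isomorphism on $\pi_j$ for $1\le j<k$.
\end{prop}

\begin{proof}
Cut every interval of the grid into at least $\nu+1$ intervals with lengths in $[b,2b]$.
This divides $\D$ into rooms.
Divide $\D^+$ in the same way, giving the two new floors to the top layer of the slab.
Write $A^+(c)$ and $W^+$ for the corresponding subsets of $X(\D^+)$.

By Lemma~\ref{lem:insert}, it suffices to consider $\sigma=\sigma_N$, which is a homotopy equivalence from $X(\D)$ to $Z\subset X(\D^+)$.
From the definitions,
$$\sigma(A(c))\subset A^+(c),\qquad \sigma(W)\subset W^+\subset Z .$$

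By Lemmas~\ref{lem:spread} and~\ref{lem:clear}, every based map $S^j\to X(\D^+)$ can be deformed into $W^+\subset Z$.
So $\sigma$ is onto on $\pi_j$.

For injectivity, let $\alpha\colon S^j\to X(\D)$ be a based map such that $\sigma\alpha$ is nullhomotopic.
By the same two lemmas, we may assume that $\alpha$ has values in $W\cap A(m-1)$.
Then $\sigma\alpha$ has values in $W^+\cap A^+(m-1)$, and it extends to a ball of dimension $j+1\le k$.
Apply Lemma~\ref{lem:spread} to this ball.
The ball ends in $A^+(m)$, and its boundary moves within $A^+(m-1-5M)=A^+(m_0)$.
Thus $\sigma\alpha$ extends to a ball contained in $A^+(m_0)$.
Apply Lemma~\ref{lem:clear} to the new ball.
It ends in $W^+$, and its boundary moves within $W^+$.
Hence $\sigma\alpha$ is nullhomotopic in $Z$, and so $\alpha$ is nullhomotopic in $X(\D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}]
Take the constant $r$ above, with $k+2$ in place of $k$.
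Explicitly, $r=2(\nu+1)(144n\nu)^n$ with $\nu=2^n(k+2)$.
The refinements $X(\D)\to X(q\D)\to\cdots$ are compositions of insertions, and all the intermediate regions are connected and $r$-thick.
By Proposition~\ref{prop:stable}, they induce isomorphisms on $\pi_1,\dots,\pi_{k+1}$.

By Proposition~\ref{prop:limit}, applied with $\D$ as the factor to be refined, their telescope is equivalent to $\Gamma(\D)$.
The component of the base state corresponds to that of the constant field $e_d$, because $\Delta$ takes this field to the base state.
Lemma~\ref{lem:boundary} with $\beta=e_d$ gives $\Gamma(\D)\simeq\Map_*(\D/\partial\D,S^n)$.
Together with Proposition~\ref{prop:loop}, this yields
$$\pi_j\bigl(\K(\D\times[0,\infty))\bigr)\cong\pi_{j+1}(X(\D))\cong\pi_{j+1}\bigl(\Map_*(\D/\partial\D,S^n)\bigr)$$
for $0\le j\le k$.
If $\D$ is a ball then $\D/\partial\D\cong S^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
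The quotient $\D/\partial\D$ is the one-point compactification of $U$.
If $n=2$, it is homotopy equivalent to the wedge of $S^2$ and $g$ circles, where $g$ is the rank of $H_1(U)$.
Then $G_\D^+\cong\pi_3(S^2)\oplus\pi_2(S^2)^g\cong\ZZ^{g+1}$.

Let $n\ge3$.
By the Pontryagin--Thom construction, $G_\D^+$ is the group of cobordism classes of closed framed curves in $U\times\RR$.
This manifold has dimension at least four, which is the stable range for curves.
So the group is the framed bordism group $\Omega_1^{\mathrm{fr}}(U)\cong H_1(U;\ZZ)\oplus\ZZ/2$.

For a balanced ball, the twist maps $G^+_\D$ onto $\ZZ$ if $n=2$~\cite[Lemma 6.2]{Sal22}.
It maps onto $\ZZ/2$ if $n\ge3$, since it is changed by a trit~\cite{KS22}, a move that can be performed in a tiling of a $3\times3\times2$ box.
In both cases it must be an isomorphism.
\end{proof}

\section{Number of flips}\label{sec:count}

In this section, we prove Theorem~\ref{thm:count}.
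All implicit constants depend only on $d\ge3$.

\begin{fact}[Theorem A of~\cite{BM22}, for spheres]\label{fact:BM}
For each finite simplicial complex $P$ there is a constant $C$ such that every nullhomotopic $\ell$-Lipschitz map $P\to S^{d-1}$ has a $C(\ell+1)$-Lipschitz nullhomotopy $P\times[0,1]\to S^{d-1}$.
\end{fact}

Let $u$ be a state of a region in $\RR^d$.
In each block choose the type $a$ that maximizes $\ip ua$, breaking ties by a fixed order.
This defines a tiling $\tl(u)$, and $\tl(u_\tl)=\tl$.

\begin{lemma}\label{lem:round}
If $\|u(v)-u'(v)\|<1/d$ for all $v$, then $\tl(u)$ and $\tl(u')$ commute.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the types chosen at $v$.
Since $\ip{u(v)}a\ge1/d$, we have $\ip{u'(v)}a>0$.
So $a'\ne-a$ and $u'(\tau_av)=u'(v)$, and the type chosen by $u'$ at $\tau_av$ is again $a'$.
Symmetrically, the type chosen by $u$ at $\tau_{a'}v$ is $a$.
Both products of the two involutions thus send $v$ to $\tau_a\tau_{a'}v$.
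\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $Q=[0,L]^d$, and let $u_1,u_2\in X(Q)$ be the states of the two tilings.
The base $[0,L]^{d-1}$ is regular, by Theorem 1 of~\cite{Sal22} and Theorem 1 of~\cite{KS22}.
So flips connect the tilings after enough vertical dominoes are added.
As in the proof of Theorem~\ref{thm:space}, it follows that $Iu_1$ and $Iu_2$ lie in the same component of $\Gamma(Q)$.
They agree on $\partial Q$, by the third item of Lemma~\ref{lem:H}.
By Lemma~\ref{lem:boundary}, they are homotopic relative to $\partial Q$.

Normalize the two fields, and place them on the bottom and the top of $Q\times[0,L]$.
On the sides, use their common boundary values.
We obtain a nullhomotopic $O(1)$-Lipschitz map $\partial[0,L]^{d+1}\to S$.
Rescale to the unit cube, place the nullhomotopy of Fact~\ref{fact:BM} in a collar, and scale back.
This gives an $O(1)$-Lipschitz extension to $[0,L]^{d+1}$.
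After adding the normalizing homotopies at both ends, we have fields $f_t$, $0\le t\le L+2$, leading from $Iu_1$ to $Iu_2$.
They have norm at least $1/2$ and are $O(1)$-Lipschitz in $(x,t)$.

Choose the odd constant $q$ large enough for Section~\ref{sec:fields}, and so that all $f_t^{(q)}$ are slow.
If $p$ and $p'$ are the nodes of slow fields $f$ and $f'$ in one cube, then
$$2\|p-p'\|\le\frac{1}{2\eta}\bigl(\delta\|p-p'\|+\sup\|f-f'\|\bigr).$$
So $\Delta$ is Lipschitz on slow fields, and the value of $\Delta(f_t^{(q)})$ at each cube moves with bounded speed.
Lemma~\ref{lem:DI} joins the endpoints of this path to $\rho u_1$ and $\rho u_2$.
In that homotopy, the path of values at a cube $v\subset qV$ depends only on $u_i(V)$ and on the position of $v$ modulo $2q$, which leaves finitely many possibilities.
Altogether, $\rho u_1$ and $\rho u_2$ are joined by a sequence of $O(L)$ states in which consecutive ones satisfy the hypothesis of Lemma~\ref{lem:round}.
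Commuting tilings of $qQ$ differ by $O(L^d)$ flips.
So the two refined tilings are joined by $O(L^{d+1})$ flips.

Next we pass from a refined tiling to the corresponding extended one.
Suppose that a tiling of a box lies in $Z_h$.
Every domino contained in floor $h$ has a copy in floor $h+1$.
Flipping all these pairs leads to the distinguished point of the fiber of $\del_h$ found in the proof of Lemma~\ref{lem:insert}.
Thus two tilings in one fiber differ by $O(L^{d-1})$ flips.
Using this $O(L)$ times, we convert any insertion into the addition of two floors with value $e_d$ at the top end of the box, at a cost of $O(L^d)$ flips.
The refinement is a composition of $O(L)$ insertions, and we convert them one by one, starting with the last.
The total cost is again $O(L^{d+1})$.

For the lower bound (compare the diameter bound in~\cite{HLT}), divide each layer of $Q$ parallel to the $x_1x_2$-plane into $L/2$ concentric square rings.
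Orient every domino from the center $p$ of its black cube to the center $p'$ of its white cube.
Let $\tl_1$ tile all the rings counterclockwise, and let $\tl_2$ tile them clockwise.
Flips connect these tilings layer by layer~\cite{Thu90}, so they have the same twist.
A flip changes the sum of $p_1p_2'-p_2p_1'$ over all dominoes by at most $2$.
The values of this sum at $\tl_1$ and $\tl_2$ differ by twice the total area enclosed by the center lines of the rings, which is
$$2L^{d-2}\sum_{i=1}^{L/2}(2i-1)^2=\frac{L^{d-1}(L^2-1)}{3}.$$
Hence at least $L^{d-1}(L^2-1)/6$ flips are needed, in any larger region.
\end{proof}

\end{document}
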